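\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\def\dist{\operatorname{dist}}
\def\supp{\operatorname{supp}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\DD{\mathbb D}
\def\CC{\mathbb C}
\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\F{\mathcal F}
\def\G{\mathcal G}
\def\L{\mathcal L}
\def\O{\mathcal O}
\def\eps{\varepsilon}
\def\phi{\varphi}

\title{On the Levi problem for $q$-complete domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract} For $1<q<n$, the $q$-completeness of a domain in
$\CC^n$ is shown to be neither a local property of the boundary nor
stable under increasing unions. A locally $q$-complete domain is
always $(q+1)$-complete, and this bound is sharp.
\end{abstract}

\maketitle

\section{Introduction and results}

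By classical theorems of Oka, Behnke--Stein and Cartan--Serre, the
following properties of an open set $D\subset\CC^n$ are equivalent:
\smallskip

(i) $D$ has a smooth strictly plurisubharmonic exhaustion function;

(ii) every point of $\partial D$ has an open neighborhood $U$ such
that $D\cap U$ satisfies (i);

(iii) $D$ is the union of an increasing sequence of open sets
satisfying (i);

(iv) $H^k(D,\F)=0$ for all $k\ge1$ and all coherent analytic sheaves
$\F$ on $D$.
\smallskip

Nikolov, Pflug, Thomas and Zwonek \cite{NPTZ} examined how far (ii)
can be relaxed. They proved that it suffices to have, near each
boundary point, a plurisubharmonic function tending to $\infty$ at
that point, and that a merely unbounded function does not suffice. We
ask whether a local description of this kind survives in the theory
of Andreotti and Grauert \cite{AG}.

Recall that a smooth real function on an $n$-dimensional complex
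manifold is {\it $q$-convex} if its Levi form has at least $n-q+1$
positive eigenvalues at every point. The manifold is {\it
$q$-complete} if it has a $q$-convex exhaustion function. Let (i)$_q$
stand for the $q$-completeness of $D$, let (ii)$_q$ and (iii)$_q$ be
the corresponding versions of (ii) and (iii), and let (iv)$_q$ be
(iv) with $k\ge q$. An open set satisfying (ii)$_q$ is called {\it
locally $q$-complete}. Condition (i)$_q$ implies the other three; for
(iv)$_q$ this is the Andreotti--Grauert vanishing theorem.

The {\it Levi problem} for $q$-complete domains asks whether (ii)$_q$
implies (i)$_q$, and the {\it union problem} asks whether (iii)$_q$
does (see the survey \cite{Col1}). Both answers are positive for
$q=1$, and also for $q\ge n$, since every open subset of $\CC^n$ is
$n$-complete \cite{GW}. The Levi problem has a positive answer for
all $q$ if $\partial D$ is $C^2$-smooth \cite{EV,Vig}. In general,
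(ii)$_q$ gives an exhaustion function which is locally a maximum of
finitely many $q$-convex functions \cite{Mat,Pet}. The smoothing
theorem of Diederich and Forn\ae ss \cite{DF} then shows that $D$ is
$\tilde q$-complete, where $\tilde q=n-\lfloor n/q\rfloor+1$.
Counterexamples with $q=1$ exist outside the class of domains in
$\CC^n$, for unions of abstract manifolds \cite{For} and for open
subsets of singular Stein spaces \cite{KO}. For domains in $\CC^n$
and $1<q<n$, both problems have, to our knowledge, remained open.

Our main result settles them, in the negative, for all these pairs
$(n,q)$.

\begin{theorem}\label{main} Let $2\le q\le n-1$. There is a bounded
Reinhardt domain $D\subset\CC^n$ which is not $q$-complete, although

{\rm (a)} $D\cap\{\Re w_1<1/3\}$ and $D\cap\{\Re w_1>-1/3\}$ are
$q$-complete;

{\rm (b)} $D$ is the union of an increasing sequence of $q$-complete
open sets.
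\end{theorem}

In particular, the local criterion of \cite{NPTZ} has no analogue for
$q$-convex functions. With one more dimension, even the vanishing
theorem is lost.

\begin{theorem}\label{coh} If $2\le q\le n-2$, then the domain in
Theorem \ref{main} can be chosen so that $H^q(D,L)\ne0$ for some
topologically trivial holomorphic line bundle $L$ on $D$.
\end{theorem}

The domain is built from the complement of a sequence of disjoint
lines in $\RR^3$. Each line is hooked under the next ones, in the
spirit of the wild arcs of Fox and Artin \cite{FA}. This produces an
obstruction in cohomology with local coefficients, which disappears
as soon as $\arg w_1$ has a single-valued branch.
\smallskip

\noindent{\it Remark.} We do not know whether Theorem \ref{coh} holds
for $q=n-1$.
\smallskip

On the positive side, no more than one eigenvalue is ever lost.

\begin{proposition}\label{plus} Every locally $q$-complete open
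subset of a Stein manifold is $(q+1)$-complete.
\end{proposition}

So $\tilde q$ may be replaced by $q+1$, and by Theorem \ref{main}
this is optimal whenever $1<q<n$. The resulting vanishing of
cohomology in degrees $\ge q+1$, and the bound $q+1$ for increasing
unions, are due to V\^aj\^aitu \cite{Vaj1,Vaj2}.

It remains to consider (iv)$_q$. This condition does not characterize
$q$-completeness either.

\begin{proposition}\label{conv} Let $n\ge8$ and $q=n-3$. There is a
union $A$ of ten three-dimensional coordinate subspaces of $\CC^n$
such that $\CC^n\setminus A$ satisfies {\rm (iv)}$_q$ but is not
$q$-complete.
\end{proposition}

The set $A$ is Reisner's example \cite{Rei}, and the obstruction is
torsion in homology. Torsion was used in this way by Col\c toiu
\cite{Col2}, for sheaves defined on the whole ambient projective
space, and by Ottem \cite{Ott}, for line bundles on compact
manifolds. Our addition is that in high codimension one reaches all
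coherent sheaves on the domain itself. A counterexample to
(iv)$_q\Rightarrow$(i)$_q$ of a different kind has been proposed in
\cite{Ala}.

\section{Proofs of Theorems 1 and 2}

We write the points of $\RR^3$ as $x=(t,s,h)$ and put $p=s+ih$,
$Q=(-1,1)^3$. We call $t$ the time and $h$ the height, and ``left''
refers to smaller $s$. For $j\ge1$ let
$$
\tau_j=10^{-j},\qquad\eps_j=10^{-j^2}.
$$
The two lines $\ell_j^+,\ell_j^-$ of {\it level} $j$ are given by
$p=p_j^\pm(t)=s_j^\pm(t)+ih_j^\pm(t)$, where
$$
s_j^\pm(t)=2^{-j}(t\mp\tau_j),\qquad
h_j^\pm(t)=\eps_j\bigl(\tfrac32\tau_j\mp t\bigr).
$$
They converge to the line $\ell_\infty=\{p=0\}$, of level $\infty$.
Hence the union $F$ of all these lines, including $\ell_\infty$, is
closed. For $|t|\le1$ we have $|s_j^\pm(t)|<2^{1-j}$ and
$|h_j^\pm(t)|<2\eps_j$. Set
$$
G=Q\setminus F.
$$
This is a domain, since each of its time slices is connected and
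meets the convex set $T=Q\cap\{h>1/2\}\subset G$.

Two lines are said to {\it cross} at time $t$ if their
$s$-coordinates agree at that time. Lines of the same level do not
cross, and lines of different levels cross exactly once. We need
three lemmas.

\begin{lemma}\label{cross}
{\rm (i)} The line $\ell_j^\pm$ crosses $\ell_{j+1}^+$ at time
$\pm2\tau_j-\tau_{j+1}$ and $\ell_{j+1}^-$ at time
$\pm2\tau_j+\tau_{j+1}$, in both cases from left to right. At these
times $h_j^\pm<-2\eps_{j+1}$.

{\rm (ii)} It crosses each line of level $k$, $j+2\le k\le\infty$, at
a time $t$ with $\tau_j\le\pm t\le1.4\,\tau_j$. At that time
$h_j^\pm>2\eps_{j+1}$.
\end{lemma}

\begin{proof} Let $k>j$ and $r=2^{j-k}$, and let $a,b$ be signs. The
line $\ell_j^a$ crosses $\ell_k^b$ from left to right at the time
$$
t=\frac{a\tau_j-rb\tau_k}{1-r},
$$
and it crosses $\ell_\infty$ at the time $a\tau_j$. This gives the
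assertions about the times. Accordingly,
$h_j^\pm\le-0.4\,\eps_j\tau_j$ in case (i) and
$h_j^\pm\ge0.1\,\eps_j\tau_j$ in case (ii). Finally,
$\eps_{j+1}\le0.01\,\eps_j\tau_j$.
\end{proof}

Thus a line of level $j$ passes under the lines of level $j+1$ and
over the lines of all higher levels. In particular, the lines are
pairwise disjoint, and each set $F\setminus\ell_j^\pm$ is closed.

For $\lambda\in\CC$ define a closed complex $1$-form on $G$ by
$$
\vartheta_\lambda=\sum_{j=1}^\infty(\lambda-2^{-j})\,
d\log\frac{p-p_j^+(t)}{p-p_j^-(t)}.
$$
The coefficients of the affine functions $p_j^\pm$ are $O(2^{-j})$,
so the series converges in $C^\infty(G)$. Its sum is affine in
$\lambda$. Put $d_\lambda\xi=d\xi+\vartheta_\lambda\wedge\xi$, and
let $\DD$ be the unit disc.

\begin{lemma}\label{obstr} There are $2$-forms $\eta_\lambda$ on $G$,
smooth in $(x,\lambda)\in G\times\CC$ and holomorphic in $\lambda$,
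such that $d_\lambda\eta_\lambda=0$ and the equation
$$
d_\lambda\xi_\lambda=\eta_\lambda,\qquad\lambda\in\DD,
$$
has no solution $\xi_\lambda$ which is smooth in $(x,\lambda)\in
G\times\DD$.
\end{lemma}

\begin{proof} Fix a base point $o\in T$ and let
$g_\lambda=\exp\int_o^x\vartheta_\lambda$. Every local branch of this
multivalued function satisfies $d(g_\lambda\xi)=g_\lambda
d_\lambda\xi$.

We first construct $\eta_\lambda$. Let $3\tau_j\le t\le5\tau_j$. Then
\begin{equation}\label{order}
0<s_{j+1}^-(t)<s_j^+(t)<s_j^-(t).
\end{equation}
At such a time all lines of level greater than $j$ satisfy $s\le
s_{j+1}^-(t)$, while $s_i^+(t)<0$ and $s_i^-(t)>s_j^-(t)$ for $i<j$.
Hence no vertical line meets both $F$ and the open convex set
$$
C_j=\{3\tau_j<t<5\tau_j,\ s_{j+1}^-(t)<s<s_j^+(t),\ |h|<2\eps_j\}.
$$
On $C_j$ we use the branch of $g_\lambda$ obtained by moving from $o$
inside $T$ and then vertically downwards.

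Let $\sigma_j$ be the segment which joins $\ell_{j+1}^-$ to
$\ell_j^+$ at the time $4\tau_j$. Choose affine coordinates
$(r,\zeta)\in\RR\times\RR^2$ in which $\sigma_j=[0,1]\times\{0\}$ and
$\{r=1/2\}$ is the plane
$$
\Pi_j=\{2s=s_{j+1}^-(t)+s_j^+(t)\}.
$$
Take a smooth $2$-form on $\RR^2$ with integral $\pm1$ and support
close to $0$; the sign will be fixed below. Let $\kappa_j$ be its
pull-back under $(r,\zeta)\mapsto\zeta/(r(1-r))$ for $0<r<1$, and $0$
elsewhere. Then $\kappa_j$ is smooth and closed off the endpoints of
$\sigma_j$, and so on $G$. It is supported in a thin double cone
around $\sigma_j$ which, apart from its two tips, lies in $C_j$. The
sets $C_j$ shrink to the point $0\notin G$. Therefore, for any
constants $c_j\in\CC$, the sum
$$
\eta_\lambda=\sum_{j=1}^\infty c_j\,g_\lambda^{-1}\kappa_j
$$
is locally finite on $G$, holomorphic in $\lambda$ and
$d_\lambda$-closed.

Now fix $\lambda$ and assume that $d_\lambda\xi=\eta_\lambda$. Let
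$G'=G\setminus\bigcup_j\supp\kappa_j$. For a loop $\gamma$ in $G'$
based at $o$ put
$$
\chi(\gamma)=\exp\int_\gamma\vartheta_\lambda,\qquad
P(\gamma)=\int_\gamma g_\lambda\xi,
$$
where $g_\lambda$ is continued along $\gamma$ from the value $1$.
Since $g_\lambda\xi$ is closed on $G'$, both numbers depend only on
the class of $\gamma$ in $\pi_1(G',o)$. Composing loops from left to
right, we have
\begin{equation}\label{cocycle}
P(\gamma\gamma')=P(\gamma)+\chi(\gamma)P(\gamma').
\end{equation}

Denote by $m_j^\pm(t)\in\pi_1(G',o)$ the usual meridian of
$\ell_j^\pm$ at time $t$. It runs from $o$ inside $T$, descends
vertically to just above the line, goes once counterclockwise around
$p_j^\pm(t)$ on a small circle in the $p$-plane, and returns the same
way. It is defined and locally constant in $t$, except when
$\ell_j^\pm$ passes under another line or through an endpoint of some
$\sigma_i$. Put $u_j(t)=m_j^+(t)m_j^-(t)$. Then
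$$
\chi(m_j^\pm(t))=\beta_j^{\pm1},\qquad\chi(u_j(t))=1,
$$
where $\beta_j=\beta_j(\lambda)=\exp(2\pi i(\lambda-2^{-j}))$. Set
$$
U_j=P(u_j(-3\tau_j)),\quad V'_j=P(u_j(3\tau_j)),\quad
V_j=P(u_j(5\tau_j)).
$$

By Lemma \ref{cross}, the meridians of level $j+1$ are constant on
each of the intervals $[-3\tau_j,-3\tau_{j+1}]$ and
$[5\tau_{j+1},3\tau_j]$. Thus
$$
P(u_{j+1}(-2\tau_j))=U_{j+1},\qquad P(u_{j+1}(2\tau_j))=V_{j+1}.
$$
On $[-3\tau_j,3\tau_j]$ the meridian $m_j^\pm$ changes only at the
two crossings in Lemma \ref{cross}(i). Thin vertical columns around
these crossings meet no third line and no $C_i$. If a line passes
from left to right under a line with meridian $a$, then its meridians
$m$ before and $m'$ after the crossing satisfy the Wirtinger relation
$ma=am'$, since both sides represent the loop around the two lines.
Applying this twice, we get
$$
m_j^\pm(-3\tau_j)\,u_{j+1}(\pm2\tau_j)
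=u_{j+1}(\pm2\tau_j)\,m_j^\pm(3\tau_j).
$$
By \eqref{cocycle},
\begin{align*}
P(m_j^+(3\tau_j))-P(m_j^+(-3\tau_j))&=(\beta_j-1)V_{j+1},\\
P(m_j^-(3\tau_j))-P(m_j^-(-3\tau_j))&=(\beta_j^{-1}-1)U_{j+1}.
\end{align*}
Since $P(u_j)=P(m_j^+)+\beta_jP(m_j^-)$, it follows that
\begin{equation}\label{rec1}
V_j'-U_j=(\beta_j-1)(V_{j+1}-U_{j+1}).
\end{equation}

For $3\tau_j\le t\le5\tau_j$ consider, in the slice at time $t$, the
rectangle with horizontal sides at the heights $\pm3/4$, left side on
$\Pi_j$, and right side slightly to the right of $s_j^-(t)$. By
\eqref{order} and the observation following it, this rectangle meets
$F$ only at the two points $p_j^\pm(t)$. The boundaries of the
rectangles sweep out a cylinder $Z\subset G$. Its two ends, joined to
$o$ inside $T$, represent $u_j(3\tau_j)$ and $u_j(5\tau_j)$. As
$\chi(u_j)=1$, the branch of $g_\lambda$ on $T$ extends to a
single-valued function on $Z$, and $d(g_\lambda\xi)=c_j\kappa_j$
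there. By Stokes' theorem, for one of the two signs of $\kappa_j$
(which is independent of $\lambda$ and $\xi$),
\begin{equation}\label{rec2}
V_j-V_j'=c_j.
\end{equation}

By \eqref{rec1} and \eqref{rec2}, the numbers $E_j=V_j-U_j$ satisfy
$$
E_j=c_j+(\beta_j-1)E_{j+1},\qquad j\ge1.
$$
For $\lambda=2^{-k}$ we have $\beta_k=1$, and hence
\begin{equation}\label{sum}
E_1=\sum_{j=1}^kc_j\prod_{i<j}\bigl(\beta_i(2^{-k})-1\bigr).
\end{equation}
The coefficient of $c_k$ is nonzero. So we may choose
$c_1,c_2,\dots$ successively in such a way that the right side of
\eqref{sum} equals $k$ for every $k$.

Suppose that, for this choice, there is a smooth family of solutions
$\xi_\lambda$. The corresponding number $E_1(\lambda)$ is the
difference of the integrals of $g_\lambda\xi_\lambda$ along two fixed
loops, so it is continuous at $\lambda=0$. This is impossible,
because $E_1(2^{-k})=k$.
\end{proof}

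For a smooth real function $\Phi(x,y)$ on an open subset of
$\RR^3\times\RR$, let $\L\Phi$ denote four times the Levi form of
$$
\CC^3\ni z\mapsto\Phi(\Re z,\Im z_1).
$$
If $\Phi$ does not depend on $y$, then $\L\Phi$ is the Hermitian
extension of the real Hessian. We call $\Phi$ {\it admissible} on a
set if $\L\Phi$ has at least two positive eigenvalues at each point
of that set. Put $J=[0,2\pi]$.

\begin{lemma}\label{line} Let $\ell\subset\RR^3$ be a line with
direction vector $e$, and let $\rho=\dist(\cdot,\ell)$. Let $\Phi$ be
smooth near $(\ell\cap\overline Q)\times J$. Assume that on this set
$\Phi$ is admissible and $\L\Phi(e)>0$. Then for every small
$\delta>0$ there is a smooth function $\theta\ge0$ on
$\RR^3\setminus\ell$ such that

{\rm (i)} $\theta=0$ for $\rho\ge\delta$, and $\theta\to\infty$ as
$\rho\to0$;

{\rm (ii)} $\Phi+\theta$ is admissible on $(N\setminus\ell)\times J$,
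where $N=\overline Q\cap\{\rho\le\delta\}$.
\end{lemma}

\begin{proof} For small $\delta$ the assumptions on $\Phi$ hold on
the compact set $N\times J$. So there are $C>c>0$ with the following
two properties on $N\times J$. First, $\L\Phi-c\|\cdot\|^2$ has two
positive eigenvalues. Second,
\begin{equation}\label{plane}
\L\Phi(ae+b\nu)+C|b|^2>0
\end{equation}
for all real unit vectors $\nu\perp e$ and all
$(a,b)\in\CC^2\setminus\{0\}$.

Let $M=C/c$. Take a smooth nonincreasing function $\omega$ with
$\omega=1$ near $0$ and $\omega=0$ on $[\delta,\infty)$, and put
$$
\theta=f(\rho),\qquad f(\rho)=\int_\rho^\infty r^{-M}\omega(r)\,dr.
$$
Then (i) holds and $f''\ge M|f'|/\rho$. The Hessian of $\theta$ has
the eigenvalue $0$ in the direction $e$, the eigenvalue $f''$ in the
direction $\nu=\nabla\rho$, and the eigenvalue $f'/\rho$ in the third
direction. Where $|f'|/\rho\le c$, the first property gives (ii).
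Elsewhere $f''\ge C$, and by \eqref{plane} the form $\L(\Phi+\theta)$
is positive definite on $\CC e+\CC\nu$.
\end{proof}

We can now define the domain. Write
$w=(w_1,w_2,w')\in\CC\times\CC\times\CC^{q-1}$. On the set where
$w_1,w_2,w'$ are all nonzero, consider the map
$$
\mu(w)=(\log|w_1|,\log|w_2|,\log\|w'\|)\in\RR^3.
$$
It is a trivial smooth bundle with the compact connected fibre
$S^1\times S^1\times S^{2q-3}$. Put
$$
D_q=\mu^{-1}(G)\subset\CC^{q+1},\qquad D=D_q\times\DD^{\,n-q-1}.
$$
These are bounded Reinhardt domains. Note that the product of a
$q$-complete manifold with a polydisc is $q$-complete.
\smallskip

\noindent{\it Proof of Theorem \ref{coh}.} Let $\lambda$ be the first
coordinate of the polydisc. Equip the trivial smooth line bundle on
$D$ with the operator
$$
\bar\partial_L=\bar\partial+(\mu^*\vartheta_\lambda)^{0,1}\wedge.
$$
Since $g_\lambda$ is holomorphic in $\lambda$, this operator
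annihilates the local branches of $g_\lambda^{-1}\circ\mu$. So it
defines a holomorphic line bundle $L$.

Let $\Theta$ be the product of $w_1^{-1}dw_1\wedge w_2^{-1}dw_2$ with
the Bochner--Martinelli form of $\CC^{q-1}\setminus\{0\}$. It is a
closed form of type $(q+1,q-2)$, and we normalize it to have integral
$1$ over the fibres of $\mu$. With $dw=dw_1\wedge\dots\wedge
dw_{q+1}$ and $\eta_\lambda$ from Lemma \ref{obstr}, write
$$
\mu^*\eta_\lambda\wedge\Theta=f_\lambda\wedge dw,
$$
where $f_\lambda$ is a $(0,q)$-form on $D_q$. On forms on $D_q$ which
are divisible by $dw$, the operator $\bar\partial_L$ coincides with
$d+\mu^*\vartheta_\lambda\wedge$. As $\eta_\lambda$ is
$d_\lambda$-closed and holomorphic in $\lambda$, the forms
$f_\lambda$ define a $\bar\partial_L$-closed $(0,q)$-form $f$ on $D$.

If $H^q(D,L)=0$, then $f=\bar\partial_Lv$ for some smooth
$(0,q-1)$-form $v$. Its restrictions $v_\lambda$ to
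$D_q\times\{(\lambda,0,\dots,0)\}$ satisfy
$$
d(v_\lambda\wedge dw)+\mu^*\vartheta_\lambda\wedge v_\lambda\wedge dw
=\mu^*\eta_\lambda\wedge\Theta.
$$
Integrate along the fibres of $\mu$. The $1$-forms
$\xi_\lambda=\mu_*(v_\lambda\wedge dw)$ are smooth in $(x,\lambda)$
and satisfy $d_\lambda\xi_\lambda=\eta_\lambda$. This contradicts
Lemma \ref{obstr}.\qed
\smallskip

\noindent{\it Proof of Theorem \ref{main}.} If $n\ge q+2$, then $D$
is not $q$-complete, by the preceding proof and the
Andreotti--Grauert theorem. This applies to $D_q\times\DD$, so $D_q$
is not $q$-complete either. It remains to prove (a) and (b), and it
is enough to do so for $D_q$.

Let $\Phi$ be admissible and let $y$ be a branch of $\arg w_1$ or of
$\arg(-w_1)$. Then $\Phi(\mu(w),y)$ is $q$-convex. Indeed, its
pull-backs under the immersions
$$
z\mapsto(\pm e^{z_1},e^{z_2},e^{z_3}a),\qquad a\in\CC^{q-1},\
\|a\|=1,
$$
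have two positive Levi eigenvalues, and two are what is required in
$\CC^{q+1}$. We shall also use the convex exhaustion function of $Q$
given by
$$
\psi(x)=\frac1{1-t^2}+\frac1{1-s^2}+\frac1{1-h^2}.
$$

(a) For $x\notin\ell_\infty$ put
$$
v=y-\log|p|,\qquad\Phi=\alpha(v)+\|x\|^2,\qquad\text{where }
\alpha(v)=\exp(e^{2v}).
$$
We have
$$
\L\Phi=\alpha'(v)\L v+4\alpha''(v)|\partial v|^2+2\|\cdot\|^2.
$$
Here $\L v$ is the Hessian of $-\log|p|$, with the eigenvalues $0$
and $\pm|p|^{-2}$. Hence $\Phi$ is admissible. Let $e=(1,e_2,e_3)$ be
the direction vector of one of the lines $\ell_j^\pm$. Since
$e_2^2+e_3^2<1$, we get $\L v(e)\ge-|p|^{-2}$. The term $y$ in $v$
gives $\Im(2\partial v(e))=-1$, so $4|\partial v(e)|^2\ge1$.
Moreover, $\alpha''(v)/\alpha'(v)\ge e^{2v}\ge|p|^{-2}$ for $y\in J$.
Therefore $\L\Phi(e)>0$ for $y\in J$.

Apply Lemma \ref{line} to $\Phi$ and to each line $\ell=\ell_j^\pm$
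in turn. We obtain functions $\theta_\ell$ and compact sets $N_\ell$.
Since $F\setminus\ell$ is closed, we may take $N_\ell$ disjoint from
$F\setminus\ell$ and from the sets chosen before, with radii $\delta$
tending to $0$. The family $(N_\ell)$ is then disjoint, and locally
finite in $Q\setminus\ell_\infty$. Consequently,
$$
\Psi=\Phi+\psi+\sum_\ell\theta_\ell
$$
is smooth and admissible on $G\times J$. All its terms are
nonnegative, and $\Psi\to\infty$ as $x\to\partial G$, uniformly in
$y\in J$.

On $D_q$ we have $|w_1|>e^{-1}>1/3$. Hence $\arg(\pm w_1)$ has a
branch $y$ with values in $(0,2\pi)$ on $D_q\cap\{\pm\Re w_1<1/3\}$.
Then
$$
\Psi(\mu(w),y)+\bigl(\tfrac13\mp\Re w_1\bigr)^{-1}
$$
is a $q$-convex exhaustion function of this set.

(b) Let $P_k$ be the union of the vertical planes through the lines
of level greater than $k$, including $\ell_\infty$. This set is
closed. Put
$$
R_k=P_k\cap\{|h|\le2\eps_{k+1}\},\qquad
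G_k=Q\setminus\Bigl(R_k\cup\bigcup_{j\le
k}(\ell_j^+\cup\ell_j^-)\Bigr).
$$
Within $Q$, the sets $R_k$ decrease to $\ell_\infty$, and $R_k$
contains all lines of level greater than $k$. So the sets $G_k$
increase to $G$. By Lemma \ref{cross}, the lines of level at most $k$
do not meet $R_k$.

The complement of $R_k$ is the union of the two open sets
$\RR^3\setminus P_k$ and $\{|h|>2\eps_{k+1}\}$, all of whose
components are convex. These two sets therefore have smooth
exhaustion functions $\psi_1,\psi_2\ge1$ with positive definite
Hessians. Take a smooth convex function $b$ on $\RR$ with $b(r)=|r|$
for $|r|\ge1$. The regularized minimum
$$
\psi_0=\tfrac12\bigl(\psi_1+\psi_2-b(\psi_1-\psi_2)\bigr),
$$
understood as $\psi_i$ where only $\psi_i$ is defined, is a positive
smooth exhaustion function of $\RR^3\setminus R_k$. It is admissible,
because where both $\psi_i$ are defined its Hessian is positive
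definite on $\ker d(\psi_1-\psi_2)$.

For large $C$, the function $\psi_0+C\|x\|^2$ satisfies the
assumptions of Lemma \ref{line} for each of the finitely many lines
of level at most $k$. Choose the sets $N_\ell$ pairwise disjoint and
disjoint from $R_k$. Then
$\psi_0+C\|x\|^2+\psi+\sum_\ell\theta_\ell$ is an admissible
exhaustion function of $G_k$ which does not depend on $y$. Thus the
sets $\mu^{-1}(G_k)$ are $q$-complete, and they increase to
$D_q$.\qed

\section{Proof of Proposition 3}

Let $D$ be a locally $q$-complete open subset of a Stein manifold
$X$. In this section $\L$ is the Levi form on $X$. Choose a locally
finite smooth partition of unity $(\beta_k)_{k\ge1}$ on $X$ such that
each $A_k=\supp\beta_k$ is compact and has an open neighborhood $U_k$
for which $D\cap U_k$ carries a $q$-convex exhaustion function
$\phi_k$. We shall replace the $\phi_k$ by staircase functions whose
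steps do not overlap.

Let $k(1),k(2),\dots$ be the sequence $1;\,1,2;\,1,2,3;\,\dots$.
Starting with $K_0=\varnothing$, choose numbers $c_i\ge i$ and
compact sets $K_i\subset D$ inductively, so that
$$
\phi_{k(i)}<c_i\ \text{ on }K_{i-1}\cap A_{k(i)},\qquad
K_i=K_{i-1}\cup\bigl(A_{k(i)}\cap\{\phi_{k(i)}\le c_i+1\}\bigr).
$$
Then $\bigcup_iK_i=D$. Let $\chi$ be smooth and nondecreasing, with
$\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. Put
$$
F_k(r)=\sum_{i:\,k(i)=k}\chi(r-c_i),\qquad f_k=F_k\circ\phi_k.
$$
Each $F_k$ is smooth, nonnegative and nondecreasing, and
$F_k(r)\to\infty$ as $r\to\infty$.

For $x\in X$ let $I(x)=\{k:x\in A_k\}$. Composing a strictly
plurisubharmonic exhaustion function of $X$ with a rapidly increasing
convex function, we obtain a smooth exhaustion function $\rho\ge0$ of
$X$ such that
\begin{equation}\label{dom}
\L\rho(x;Y)>\sum_{k,l\in I(x)}(|k-l|+2)\,|\L\beta_k(x;Y)|,\qquad
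x\in X,\ Y\ne0.
\end{equation}
We claim that
$$
\Psi=\rho+\sum_k\beta_kf_k
$$
is a $(q+1)$-convex exhaustion function of $D$.

The set $\{\Psi\le c\}$ lies in the compact set $\{\rho\le c\}$,
which meets only finitely many $A_k$. It is covered by the
corresponding sets $A_k\cap\{f_k\le c\}$, and these are compact in
$D$. So $\Psi$ is an exhaustion function.

Fix $x\in D$. Let $m$ be the first index with $x\in K_m$, and let
$l=k(m)$; then $l\in I(x)$. Suppose that $k(i)\in I(x)$. Near $x$,
the function $\chi(\phi_{k(i)}-c_i)$ equals $1$ if $i<m$, and equals
$0$ if $i>m$. Hence every $f_k$ with $k\in I(x)\setminus\{l\}$ is
constant near $x$. In any initial part of the sequence $(k(i))$, the
numbers of occurrences of $k$ and of $l$ differ by at most $|k-l|+1$.
It follows that
$$
|f_k(x)-f_l(x)|\le|k-l|+2,\qquad k\in I(x).
$$
Since $\sum_k\L\beta_k=0$, on the subspace $\ker\partial\phi_l(x)$ we
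have
$$
\L\Psi=\L\rho+\sum_{k\in I(x)}(f_k-f_l)\L\beta_k
+\beta_lF_l'(\phi_l)\L\phi_l.
$$
The form $\L\phi_l$ is positive definite on a subspace of codimension
at most $q-1$. By \eqref{dom}, $\L\Psi$ is positive definite on the
intersection of the two subspaces, which has codimension at most
$q$.\qed

\section{Proof of Proposition 4}

For a coherent sheaf $\F$ on an open set $\Omega\subset\CC^n$, let
$\F_{[r]}$ be the subsheaf of sections whose support has dimension at
most $r$. Let $\F^{[r]}$ be the sheaf associated with the presheaf
$U\mapsto\varinjlim_S\Gamma(U\setminus S,\F)$, where $S$ runs through
the analytic subsets of $U$ of dimension at most $r$. We shall use
three known facts.
\smallskip

(A) The sheaf $\F_{[r]}$ is coherent. If $\F_{[r+1]}=0$, then
$\F^{[r]}$ is coherent (see \cite{ST}).

(B) If $\CC^n\setminus\Omega$ is an analytic set of dimension at most
$r$ and $\F=\F^{[r+1]}$, then $\F$ extends to a coherent sheaf on
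$\CC^n$ (Trautmann, Frisch--Guenot, Siu; see \cite{Siu1,ST}).

(C) If $\dim\supp\F\le r$, where $r\ge1$, then $H^k(\Omega,\F)=0$ for
$k\ge r$ (see \cite{Siu2}; the support has no compact component of
positive dimension).
\smallskip

Let $\Delta$ be the triangulation of $\RR\mathbb P^2$ with the
vertices $1,\dots,6$ and ten triangles. We regard it as a family of
subsets of $\{1,\dots,n\}$, including the empty set. Put
$$
A=\{z\in\CC^n:\{i:z_i\ne0\}\in\Delta\},\qquad D=\CC^n\setminus A.
$$
The map $z\mapsto(|z_1|,\dots,|z_n|)$ retracts $A\cap S^{2n-1}$ onto
a copy of $\RR\mathbb P^2$. So, with coefficients in $\ZZ/2$,
$$
H_{2n-3}(D)\cong H^3_c(D)\cong H_c^2(A)\cong H^1(A\cap S^{2n-1})\ne0.
$$
By Morse theory, a $q$-complete manifold of dimension $n$ has no
homology in degrees $\ge n+q$ (see \cite{Sor}). Since $n+q=2n-3$, the
domain $D$ is not $q$-complete.

Next we show that
\begin{equation}\label{ext}
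H^k(D,\G)=0\quad\text{for }k\ge q\text{ and }\G\text{ coherent on
}\CC^n.
\end{equation}
Cover $D$ by the Stein sets $U_I=\{z:z_i\ne0\text{ for }i\in I\}$,
$I\notin\Delta$. Split Laurent expansions according to the set
$N\subset\{1,\dots,n\}$ of variables with negative exponent. The
\v Cech complex of regular functions for this cover then becomes a
finite direct sum $\bigoplus_NC_N^\bullet\otimes V_N$. Here
$C_N^\bullet$ is a complex of finite-dimensional vector spaces, and
$V_N\ne0$ is the span of the monomials of type $N$.

The coordinate ring of $A$ is Cohen--Macaulay \cite{Rei}, so its
projective dimension over $\CC[z]$ is $n-3=q$. For a square-free
monomial ideal $\mathfrak a$, the local cohomology $H^k_{\mathfrak
a}(\CC[z])$ vanishes when $k$ exceeds the projective dimension of
$\CC[z]/\mathfrak a$ (see \cite{Lyu}). Hence $H^k(C_N^\bullet)=0$ for
all $N$ and all $k\ge q$.

Let $\G'$ be the pull-back of $\G$ to $D\times\CC^n$ under the second
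projection. Its sections over $U_I\times\CC^n$ are the holomorphic
maps from $U_I$ to the Fr\'echet space $\Gamma(\CC^n,\G)$. Its
\v Cech complex therefore splits in the same way, with the same
$C_N^\bullet$. So $H^k(D\times\CC^n,\G')=0$ for $k\ge q$. If $(z,z')$
are the coordinates on $D\times\CC^n$, the functions $z_i-z_i'$ form
a regular sequence on $\G'$. Their Koszul complex is a finite left
resolution of $\G|_D$, placed on the diagonal, by finite sums of
copies of $\G'$. This proves \eqref{ext}.

Finally, let $\F$ be any coherent sheaf on $D$. By (A), the sheaves
$\F_1=\F/\F_{[5]}$ and $\F_2=\F_1^{[4]}$ are coherent. The natural
map $\F_1\to\F_2$ is injective, and its cokernel has support of
dimension at most $4$. In particular, $\F_2^{[4]}=\F_1^{[4]}=\F_2$.
Since $\dim A=3$, it follows from (B) that $\F_2$ extends coherently
to $\CC^n$. Let $k\ge q$; then $k\ge5$. By \eqref{ext} and (C),
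$$
H^k(D,\F_2)=0,\qquad H^{k-1}(D,\F_2/\F_1)=0,\qquad
H^k(D,\F_{[5]})=0.
$$
The first two equalities give $H^k(D,\F_1)=0$, and the third then
gives $H^k(D,\F)=0$.\qed

\end{document}
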